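\documentclass[]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\arcosh}{arcosh}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[The optimal De Lellis--M\"uller constant]{Minkowski's inequality for nonconvex surfaces and the optimal De Lellis--M\"uller constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove a sharp lower bound for the signed total mean curvature of an arbitrary closed surface embedded in Euclidean three-space: the relative failure of Minkowski's inequality never exceeds the relative excess of the Willmore energy.
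  As a consequence, the optimal constant in the area-normalized rigidity estimate of De Lellis and M\"uller for nearly umbilical surfaces is $2$, and every extremizing sequence converges to a doubly covered sphere.
  We also show that the total mean curvature is positive up to the sharp Willmore threshold $8\pi$, and we determine the negative spontaneous curvatures for which the round sphere minimizes the Helfrich energy at fixed area.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By a {\em surface} we mean a smooth, closed, connected surface $\Sigma$ embedded in $\R^3$; immersions are treated in Remark \ref{rem:immersed}.
We write $A$ for its area, $\nu$ for the outer unit normal, $S=d\nu$ for the shape operator, and $H=\frac12\tr S$, so that $S=\Id$ and $H=1$ on the unit sphere.
We address two questions, with no assumption on convexity, symmetry or genus.
The first is by how much Minkowski's inequality can fail.
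The second is the value of the best constant in the De Lellis--M\"uller estimate.

\subsection{Minkowski's inequality for nonconvex surfaces}

Minkowski's inequality states that convex surfaces satisfy
\begin{equation}\label{eq:Minkowski}
  \int_\Sigma H\geq\sqrt{4\pi A}.
\end{equation}
It remains true for mean-convex star-shaped surfaces \cite{GuanLi} and, as observed by Huisken, for outward-minimizing ones (see \cite{AFM}).

For general surfaces, much of the work concerns $\int_\Sigma|H|$.
In the simply-connected axisymmetric class, Dalphin, Henrot, Masnou and Takahashi \cite{DHMT} proved \eqref{eq:Minkowski} with $|H|$ in place of $H$, and Miura \cite{Miura} adapted their rearrangements to Topping's conjecture $\int_\Sigma|H|>\pi\operatorname{diam}(\Sigma)$.
Both problems were recently settled without symmetry.
Topping \cite{Topping} proved his conjecture for embedded surfaces, and Miura \cite{Miura2026} extended it to immersions.
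The inequality $\int_\Sigma|H|\geq\sqrt{4\pi A}$ was proved by Li and Li \cite{LiLi} and by Fogagnolo and Mazzieri \cite{FM}; see also \cite{MW}.

The signed integral behaves differently.
It is unbounded below at fixed area \cite{DHMT}, and \eqref{eq:Minkowski} fails for surfaces arbitrarily close to a round sphere in $C^1\cap W^{2,p}$, $p<\infty$ \cite{CEK}.
A general lower bound thus needs a correction term, and the natural one is the Willmore energy $\int_\Sigma H^2\geq4\pi$.
For nearly umbilical surfaces, bounds of this type are given by Kuwert and Scheuer \cite{KS}.
Our main theorem gives the sharp global bound.

\begin{theorem}\label{thm:main}
  Every surface $\Sigma\subset\R^3$ satisfies
  \begin{equation}\label{eq:main}
    1-\frac{1}{\sqrt{4\pi A}}\int_\Sigma H\ \leq\ \frac{1}{4\pi}\int_\Sigma H^2-1,
  \end{equation}
  with equality only for round spheres.
  In every genus, \eqref{eq:main} becomes false if its right-hand side is multiplied by a constant less than $1$.
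\end{theorem}

The constant is dictated by a {\em double sphere}, that is, two nearly coincident nested spheres joined by small catenoidal necks.
The mean curvatures of the two sheets cancel in $\int_\Sigma H$ and add up in $\int_\Sigma H^2$, so both sides of \eqref{eq:main} tend to $1$.

The first consequence concerns the sign of the total mean curvature; see Scharrer and West \cite{SW} for earlier work on the Willmore energy under a constraint on $A^{-1/2}\int_\Sigma H$.

\begin{corollary}\label{cor:positive}
  If $\int_\Sigma H^2\leq8\pi$, then $\int_\Sigma H>0$.
  In no genus can $8\pi$ be replaced by a larger number.
\end{corollary}

The second concerns the Helfrich energy $\int_\Sigma(H-c_0)^2$ with a negative spontaneous curvature $c_0$.
In any class where \eqref{eq:Minkowski} holds, round spheres minimize this energy at fixed area.
Among all surfaces there is a transition, which we locate exactly.

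\begin{corollary}\label{cor:Helfrich}
  Let $r>0$ and $c_0\leq0$, and consider $\int_\Sigma(H-c_0)^2$ among all surfaces of area $4\pi r^2$.
  If $|c_0|r\leq1/2$, then the minimizers are exactly the round spheres.
  If $|c_0|r>1/2$, then round spheres are not minimizers.
  If $1/2<|c_0|r\leq1/\sqrt2$, then the infimum equals $8\pi+4\pi c_0^2r^2$ and is not attained.
\end{corollary}

\subsection{The De Lellis--M\"uller estimate}

Let $S^\circ=S-H\,\Id$ be the tracefree part of $S$, and let $r=\sqrt{A/4\pi}$.
A totally umbilical surface is a round sphere.
De Lellis and M\"uller \cite{DLM} made this quantitative by proving that
\begin{equation}\label{eq:DLM}
  \|S-r^{-1}\Id\|_{L^2(\Sigma)}\leq C\,\|S^\circ\|_{L^2(\Sigma)}
\end{equation}
with a universal constant $C$.
Their proof uses conformal parametrizations and compensation compactness, and to our knowledge no numerical value of $C$ has been available for general surfaces.
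The estimate is often stated with $1/r$ replaced by the average of $H$; the two forms are equivalent up to the value of $C$.

As pointed out in \cite[\S1.1]{Miura}, the optimal constant is known for convex surfaces \cite{Perez} and for outward-minimizing ones \cite{AFM}.
Its value there is $\sqrt2$.
In genus zero, the estimate with $C=\sqrt2$ is equivalent to \eqref{eq:Minkowski}, so it fails in general.
Theorem \ref{thm:main} yields the optimal constant for all surfaces.

\begin{theorem}\label{thm:DLM}
  Every surface $\Sigma\subset\R^3$ of genus $g$ satisfies
  \begin{equation}\label{eq:sharpDLM}
    \int_\Sigma|S-r^{-1}\Id|^2\leq4\int_\Sigma|S^\circ|^2-24\pi g,
  \end{equation}
  with equality only for round spheres.
  The optimal constant in \eqref{eq:DLM} is $C=2$.
\end{theorem}

We also identify the surfaces that are nearly optimal.

\begin{theorem}\label{thm:extremal}
  Let $\{\Sigma_j\}_j$ be nonround surfaces of area $8\pi$ for which the ratio $\|S-r^{-1}\Id\|_{L^2}/\|S^\circ\|_{L^2}$ tends to $2$.
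  Then $\Sigma_j$ has genus zero for large $j$, and after translations $\Sigma_j$ converges as a varifold to the unit sphere with multiplicity two.
\end{theorem}

For the form of \eqref{eq:DLM} with the average of $H$, we obtain explicit upper and lower bounds but not the optimal constant; see Remark \ref{rem:average}.

The proof of Theorem \ref{thm:main} splits the area into a visible and a hidden part.
A related splitting, by means of the mean-convex hull, is used for $\int_\Sigma|H|$ in \cite{FM}.
Here we use a density $0\leq m\leq1$, extracted from the $p$-capacitary inequalities of Agostiniani, Fogagnolo and Mazzieri \cite{AFM}, for which \eqref{eq:Minkowski} holds with $m\,dA$ in place of $dA$.
The remaining part $(1-m)\,dA$ may carry negative mean curvature, so its mass must be estimated sharply.

For this we average Simon's monotonicity identity \cite{Simon} over the base point and rewrite the result as an integral over lines.
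Such passages from pairs of points to lines are classical \cite{Santalo}, and chord integrals have recently been used for isoperimetric problems in \cite{CGW}.
The key observation is that, on a line meeting $\Sigma$ in $N$ points, the integrand is the sum of the squared off-diagonal entries of an $N\times N$ matrix of rank at most two with unit diagonal.
The standard inequality between trace, rank and Hilbert--Schmidt norm, combined with the fact that $N$ is even, then gives the required bound.

Section \ref{sec:Minkowski} contains the proof of \eqref{eq:main}.
In Section \ref{sec:DLM} we construct double spheres and deduce the remaining statements.

\subsection{Notation}

Integrals over $\Sigma$ are taken with respect to area, $K=\det S$ is the Gauss curvature, and $H_\pm=\max\{\pm H,0\}$.
The bounded domain enclosed by $\Sigma$ is denoted by $\Omega$.
We use the scale-invariant quantities
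\begin{equation*}
  \mu:=\frac{1}{\sqrt{4\pi A}}\int_\Sigma H,\qquad s:=\frac{1}{4\pi}\int_\Sigma H^2-1,
\end{equation*}
so that \eqref{eq:main} reads $\mu\geq1-s$.
For a compact set $E\subset\R^3$ we put
\begin{equation*}
  P(E):=\frac1\pi\int_{\Sp}|E_\omega|\,d\omega,
\end{equation*}
where $|E_\omega|$ is the area of the orthogonal projection of $E$ onto $\omega^\perp$.
We abbreviate $P:=P(\Sigma)=P(\overline\Omega)$.
For convex surfaces $P=A$ by Cauchy's formula.

\section{Minkowski's inequality for nonconvex surfaces}\label{sec:Minkowski}

We shall prove the following stronger form of \eqref{eq:main}.

\begin{theorem}\label{thm:profile}
  Every surface satisfies $\mu\geq\varphi(s)$, where
  \begin{equation*}
    \varphi(s):=
    \begin{cases}
      \sqrt{1-s/2}-s/\sqrt2 & (0\leq s\leq1),\\[2pt]
      (1-s)/\sqrt{1+s} & (s\geq1).
    \end{cases}
  \end{equation*}
  If $s=1$, then $\mu>0$.
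\end{theorem}

\subsection{The visible part}

For $1<p<3$, let $u$ be the $p$-capacitary potential of $\Omega$:
\begin{equation*}
  \dv(|\nabla u|^{p-2}\nabla u)=0\ \text{ in }\R^3\setminus\overline\Omega,\qquad u=1\ \text{ on }\overline\Omega,\qquad u\to0\ \text{ at infinity}.
\end{equation*}
It is $C^1$ up to $\Sigma$ from the outside, and the $p$-capacity of $\Omega$ is
\begin{equation}\label{eq:capacity}
  \int_{\R^3}|\nabla u|^p=\int_\Sigma|\nabla u|^{p-1}.
\end{equation}
We use the following known result, which requires no curvature assumption.

\begin{theorem}[\cite{AFM}]\label{thm:AFM}
  The function $f:=\frac{p-1}{3-p}|\nabla u|$ on $\Sigma$ satisfies
  \begin{equation}\label{eq:AFM}
    \int_\Sigma Hf^{p-1}\ \geq\ \int_\Sigma f^p\ \geq\ 4\pi\Big(\frac1{4\pi}\int_\Sigma f^{p-1}\Big)^{\frac{2-p}{3-p}}.
  \end{equation}
\end{theorem}

In the notation of \cite{AFM}, these are the effective monotonicity inequalities $U_p'(1)\geq0$ and $U_p(1)\geq\lim_{\tau\downarrow0}U_p(\tau)$ for
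$U_p(\tau)=\tau^{-2/(3-p)}\int_{\{u=\tau\}}|\nabla u|^p$.
Note that $U_p'(1)=\frac{2}{p-1}\int_\Sigma|\nabla u|^{p-1}(H-f)$ in our normalization of $H$.

In \cite{AFM} the weight $f^{p-1}$ is removed by H\"older's inequality, at the price of replacing $H$ by $|H|$.
We keep the weight and pass to the limit $p\to1$.

\begin{lemma}[Visible part]\label{lem:visible}
  There is a measurable function $m:\Sigma\to[0,1]$ such that
  \begin{equation}\label{eq:visible}
    \int_\Sigma m\geq P\qquad\text{and}\qquad\int_\Sigma Hm\geq\Big(4\pi\int_\Sigma m\Big)^{1/2}.
  \end{equation}
\end{lemma}

\begin{proof}
  {\em Step 1.}
  Choose $\rho>0$ such that each $x\in\Sigma$ lies on the boundary of a ball $B_\rho(x_0)\subset\Omega$.
  The function
  $$y\mapsto\big(\rho/|y-x_0|\big)^{\frac{3-p}{p-1}}$$
  is $p$-harmonic outside $\overline\Omega$, is at most $1$ on $\Sigma$, and vanishes at infinity.
  By the comparison principle it lies below $u$ outside $\Omega$, and it agrees with $u$ at $x$.
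  Since $|\nabla u|=-\partial_\nu u$ on $\Sigma$, we get $f(x)\leq1/\rho$.

  Thus $0\leq f^{p-1}\leq\rho^{1-p}$.
  Along a sequence $p\downarrow1$, the functions $f^{p-1}$ converge weakly-$*$ in $L^\infty(\Sigma)$ to some $m$ with $0\leq m\leq1$.
  The second inequality in \eqref{eq:visible} is the limit of \eqref{eq:AFM}.

  {\em Step 2.}
  Since $(\frac{p-1}{3-p})^{p-1}\to1$, we see from \eqref{eq:capacity} that $\|\nabla u\|_{L^p}^p\to\int_\Sigma m$ along the same sequence.
  Let $p\leq2$, $p^*=\frac{3p}{3-p}$ and $q=\frac{2p}{3-p}$, so that $(q-1)\frac{p}{p-1}=p^*$.
  H\"older's inequality and the Sobolev inequality $\|u\|_{L^{p^*}}\leq4\|\nabla u\|_{L^p}$ give
  \begin{equation}\label{eq:Sobolev}
    \int_{\R^3}|\nabla u^q|\leq q\|u\|_{L^{p^*}}^{q-1}\|\nabla u\|_{L^p}\leq q\,4^{q-1}\|\nabla u\|_{L^p}^q.
  \end{equation}
  The right-hand side tends to $\int_\Sigma m$.

  On every line meeting $\overline\Omega$, the function $u^q$ has total variation at least $2$.
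  Hence $\int_{\R^3}|\omega\cdot\nabla u^q|\geq2|\Sigma_\omega|$ for every $\omega\in\Sp$.
  Integrating in $\omega$ and using $\int_{\Sp}|\omega\cdot e|\,d\omega=2\pi|e|$, we obtain $\int_{\R^3}|\nabla u^q|\geq P$.
  Together with \eqref{eq:Sobolev} this proves the first inequality in \eqref{eq:visible}.
\end{proof}

\subsection{The hidden part}

The mass of $1-m$ is at most $A-P$, which we now bound by the Willmore energy.
For distinct $x,y\in\Sigma$ let
\begin{equation*}
  k(x,y):=\frac{2(y-x)\cdot\nu(y)}{|y-x|^2}.
\end{equation*}
This is the signed curvature of the sphere (or plane) through $x$ that is tangent to $\Sigma$ at $y$.
It is bounded, because $\Sigma$ is smooth and embedded.
We recall a special case of Simon's monotonicity identity \cite{Simon}.

\begin{lemma}\label{lem:Simon}
  For every $x\in\Sigma$,
  \begin{equation}\label{eq:Simon}
    \int_\Sigma\big(H(y)-k(x,y)\big)^2\,dy=4\pi s.
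  \end{equation}
  In particular $s\geq0$, and $s=0$ only for round spheres.
\end{lemma}

\begin{proof}
  The vector field $Y(y)=(y-x)/|y-x|^2$ satisfies $2Y\cdot\nu=k$ and $\dv_\Sigma Y=k^2/2$.
  Apply the divergence theorem on $\Sigma\setminus B_\varepsilon(x)$.
  The boundary term tends to $-2\pi$ as $\varepsilon\to0$, so that $\frac12\int_\Sigma k^2=\int_\Sigma Hk-2\pi$.
  This is \eqref{eq:Simon}.
  If $s=0$, then $k(x,y)=H(y)$ for all $x\neq y$, and so $\Sigma$ lies in a single sphere tangent at $y$.
\end{proof}

We parametrize lines as $L=z+\R\omega$ with $\omega\in\Sp$ and $z\in\omega^\perp$, and use the measure $dL=\frac12\,dz\,d\omega$.
By Sard's theorem, almost every line is transversal to $\Sigma$.
Such a line meets $\Sigma$ in an even number $N=N(L)$ of points $x_i=z+t_i\omega$, and we put $a_i:=\omega\cdot\nu(x_i)\neq0$.
Crofton's formula and the definition of $P$ give
\begin{equation}\label{eq:Crofton}
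  \int N\,dL=\pi A,\qquad\int_{\{N>0\}}dL=\frac{\pi P}{2}.
\end{equation}

We also need a two-point version: for every Borel function $F\geq0$ on $\Sigma\times\Sigma$,
\begin{equation}\label{eq:twopoint}
  \int_\Sigma\int_\Sigma F(x,y)\,dy\,dx\ \geq\ \int\sum_{i\neq j}F(x_i,x_j)\frac{(t_j-t_i)^2}{|a_i||a_j|}\,dL.
\end{equation}
Indeed, for fixed $x$ the map $y\mapsto\omega=(y-x)/|y-x|$ has Jacobian $|\omega\cdot\nu(y)|/|y-x|^2$, and for fixed $\omega$ the projection $x\mapsto z$ has Jacobian $|\omega\cdot\nu(x)|$.
Discard the pairs $(x,y)$ at which one of these vanishes, and apply the area formula twice.
This gives the integral with respect to $dz\,d\omega$ of the sum over $t_i<t_j$.
By the symmetry $\omega\mapsto-\omega$, it equals the right-hand side of \eqref{eq:twopoint}.

\begin{lemma}[Hidden part]\label{lem:hidden}
  Every surface satisfies
  \begin{equation}\label{eq:lines}
    2\pi sA\geq\int N(N-2)\,dL,
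  \end{equation}
  and consequently
  \begin{equation}\label{eq:shadow}
    \frac PA\geq\max\Big\{1-\frac s2,\ \frac1{1+s}\Big\}.
  \end{equation}
\end{lemma}

\begin{proof}
  {\em Step 1.}
  Fix a transversal line with $N\geq2$, and write $H_j=H(x_j)$.
  Define an $N\times N$ matrix $B$ by
  \begin{equation*}
    B_{ij}:=\sqrt{\frac{|a_j|}{|a_i|}}\Big(1-\frac{H_j}{2a_j}(t_j-t_i)\Big).
  \end{equation*}
  Since $k(x_i,x_j)=2a_j/(t_j-t_i)$, we have
  \begin{equation*}
    \big(H_j-k(x_i,x_j)\big)^2\frac{(t_j-t_i)^2}{|a_i||a_j|}=4B_{ij}^2\qquad(i\neq j).
  \end{equation*}
  Integrating \eqref{eq:Simon} in $x$ and using \eqref{eq:twopoint}, we therefore obtain
  \begin{equation}\label{eq:offdiagonal}
    \pi sA\geq\int\sum_{i\neq j}B_{ij}^2\,dL.
  \end{equation}

  {\em Step 2.}
  The diagonal entries of $B$ are all $1$.
  Moreover, every column of $B$ lies in the plane spanned by the two vectors
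  $$\big(|a_i|^{-1/2}\big)_{i=1}^N\qquad\text{and}\qquad\big(t_i|a_i|^{-1/2}\big)_{i=1}^N.$$
  Let $\Pi$ be the orthogonal projection of $\R^N$ onto this plane.
  Then $B=\Pi B$, and the Cauchy--Schwarz inequality gives
  \begin{equation*}
    N^2=\big(\tr(\Pi B)\big)^2\leq\Big(\sum_{i,j}\Pi_{ij}^2\Big)\Big(\sum_{i,j}B_{ij}^2\Big)=2\Big(N+\sum_{i\neq j}B_{ij}^2\Big).
  \end{equation*}
  Hence $\sum_{i\neq j}B_{ij}^2\geq N(N-2)/2$, and \eqref{eq:lines} follows from \eqref{eq:offdiagonal}.

  {\em Step 3.}
  Since $N$ is even, $(N-2)(N-4)\geq0$, that is, $N(N-2)\geq4(N-2)$.
  Integrating over $\{N>0\}$ and using \eqref{eq:Crofton}, we get $2\pi sA\geq4\pi(A-P)$.
  This is the first bound in \eqref{eq:shadow}.
  For the second, \eqref{eq:Crofton} and the Cauchy--Schwarz inequality give $\int N^2\,dL\geq2\pi A^2/P$.
  Thus $2\pi sA\geq2\pi A^2/P-2\pi A$.
\end{proof}

\subsection{Combining the two parts}

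\begin{proof}[Proof of Theorem \ref{thm:profile}]
  {\em Step 1.}
  The Gauss map sends the set $\{S\geq0\}$ onto $\Sp$, and on this set $0\leq K\leq H_+^2$.
  Hence $\int_\Sigma H_+^2\geq4\pi$, or equivalently
  \begin{equation*}
    \int_\Sigma H_-^2\leq4\pi s.
  \end{equation*}
  Let $m$ be as in Lemma \ref{lem:visible}, and put $\theta:=A^{-1}\int_\Sigma m\in[P/A,1]$.
  Since $(1-m)^2\leq1-m$, we have
  \begin{equation*}
    \int_\Sigma H(1-m)\geq-\Big(\int_\Sigma H_-^2\Big)^{1/2}\Big(\int_\Sigma(1-m)\Big)^{1/2}\geq-\sqrt{4\pi sA(1-\theta)}.
  \end{equation*}
  Adding $\int_\Sigma Hm\geq\sqrt{4\pi A\theta}$, we obtain
  \begin{equation}\label{eq:theta}
    \mu\geq\sqrt\theta-\sqrt{s(1-\theta)}.
  \end{equation}
  The right-hand side is increasing in $\theta$.
  By \eqref{eq:shadow} we may replace $\theta$ by $1-s/2$ if $s\leq1$, and by $1/(1+s)$ if $s\geq1$.
  This gives $\mu\geq\varphi(s)$.

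  {\em Step 2.}
  Suppose that $s=1$ and $\mu\leq0$.
  Then \eqref{eq:theta} gives $\theta\leq1/2$, so $P\leq A/2$.
  Writing $N(N-2)=(N-4)^2+6N-16$ in \eqref{eq:lines} and using \eqref{eq:Crofton}, we find
  \begin{equation*}
    2\pi A\geq\int_{\{N>0\}}(N-4)^2\,dL+6\pi A-8\pi P\geq\int_{\{N>0\}}(N-4)^2\,dL+2\pi A.
  \end{equation*}
  Thus $N=4$ for almost every line meeting $\Sigma$.

  Now take a point of $\Sigma$ farthest from the origin.
  There $S$ is positive definite, and the tangent plane meets $\Sigma$ at no other point.
  A parallel plane slightly further inside meets $\Sigma$ transversally in a single strictly convex curve.
  A line in that plane passing through the inside of this curve meets $\Sigma$ transversally in exactly two points, and so do all nearby lines.
  Hence $N=2$ on a set of positive measure, a contradiction.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main} and its equality case]
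  On $[0,1]$ the function $\psi(s):=\varphi(s)-(1-s)$ vanishes at both endpoints and satisfies $\psi''\leq-1/16$.
  Hence $\psi(s)\geq s(1-s)/32$ there.
  For $s\geq1$ we have $\psi(s)\geq(1-1/\sqrt2)(s-1)$.
  Theorem \ref{thm:profile} thus gives, in both cases,
  \begin{equation}\label{eq:gap}
    \mu-(1-s)\geq\frac1{32}\min\{s,1\}\,|1-s|.
  \end{equation}
  This proves \eqref{eq:main}.
  Equality forces $s=0$ or $s=1$.
  The latter is excluded by Theorem \ref{thm:profile}, and the former means that $\Sigma$ is a round sphere.
\end{proof}

\section{The De Lellis--M\"uller estimate}\label{sec:DLM}

\subsection{Double spheres}

The following example is a variant of the familiar one (cf.\ \cite[\S1.1]{Miura}).
We deform the inner sheet slightly in order to make the total mean curvature negative.

\begin{lemma}\label{lem:double}
  For every $g\geq0$ there is a sequence of surfaces of genus $g$ such that $\mu<0$, $\mu\to0$ and $s\to1$.
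\end{lemma}

\begin{proof}
  Fix a small $\delta>0$.

  {\em Step 1.}
  Near each pole, write the unit sphere as a graph over its tangent plane.
  Using cutoff functions on disks of radius $\eta$, replace the graph function near the center by $0$ at one pole and by $x_1x_2$ at the other.
  The second derivatives stay bounded as $\eta\to0$, so the Willmore energy and the area change by $O(\eta^2)$.
  We thus obtain an embedded sphere $\Gamma$ which contains a flat disk, has a point with $K<0$, and satisfies $\int_\Gamma H^2<4\pi+\delta$ and $|\Gamma|>2\pi$.

  Choose a smooth function $v\geq0$ on $\Gamma$, not identically zero and supported in $\{K<0\}$.
  For small $t,d\geq0$ let
  $$\Gamma_{t,d}:=\{x-(d+tv(x))\nu(x)\mid x\in\Gamma\}.$$
  The first variation of the total mean curvature under a normal velocity $\phi$ is $\int K\phi$.
  Since $-\int_\Gamma Kv>0$, we can fix a small $t>0$ such that
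  \begin{equation}\label{eq:inner}
    0<\int_{\Gamma_{t,0}}H-\int_\Gamma H<\delta,\qquad\int_{\Gamma_{t,0}}H^2<4\pi+\delta.
  \end{equation}

  {\em Step 2.}
  For small $d>0$ the surface $\Gamma_{t,d}$ lies strictly inside $\Gamma$, and the two contain parallel flat disks at distance $d$.
  In these, select $g+1$ disjoint pairs of coaxial disks of a fixed radius $2\ell$.
  For each pair use cylindrical coordinates in which the disks are $\{|z|=d/2,\ \varrho\leq2\ell\}$.
  Let $d=2\varepsilon\arcosh(2\ell/\varepsilon)$, and replace the pair by the neck
  \begin{equation*}
    |z|=\zeta(\varrho)\,\varepsilon\arcosh(\varrho/\varepsilon)+\big(1-\zeta(\varrho)\big)\frac d2,\qquad\varepsilon\leq\varrho\leq2\ell.
  \end{equation*}
  Here $0\leq\zeta\leq1$ is a fixed cutoff function, equal to $1$ on $[0,\ell]$ and to $0$ near $2\ell$.
  The result is a surface $\Sigma$ of genus $g$, whose outer normal is opposite to that of $\Gamma_{t,d}$ on the inner sheet.

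  Each neck is a catenoid for $\varrho\leq\ell$.
  For $\ell\leq\varrho\leq2\ell$ it consists of two graphs tending to zero in $C^2$ as $\varepsilon\to0$.
  Hence
  \begin{equation*}
    \int_\Sigma H\to\int_\Gamma H-\int_{\Gamma_{t,0}}H,\qquad\int_\Sigma H^2\to\int_\Gamma H^2+\int_{\Gamma_{t,0}}H^2.
  \end{equation*}
  By \eqref{eq:inner}, for small $\varepsilon$ we have $-\delta<\int_\Sigma H<0$, $\int_\Sigma H^2<8\pi+2\delta$ and $A>2\pi$.
  Also $s>1$ by \eqref{eq:main}.
  Letting $\delta\to0$ gives the sequence.
\end{proof}

Along this sequence $(1-\mu)/s\to1$, which completes the proof of Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:positive}]
  If $s<1$, then $\mu\geq1-s>0$, and the case $s=1$ is part of Theorem \ref{thm:profile}.
  Optimality follows from Lemma \ref{lem:double}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Helfrich}]
  With $\lambda:=2|c_0|r$ we have
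  $$\int_\Sigma(H-c_0)^2=4\pi\Big(1+\frac{\lambda^2}{4}+s+\lambda\mu\Big).$$
  The quantity $s+\lambda\mu$ equals $\lambda$ for a round sphere, and tends to $1$ along the sequence of Lemma \ref{lem:double}, rescaled to area $4\pi r^2$.
  So round spheres are not minimizers if $\lambda>1$.

  If $0\leq\lambda\leq1$, then $s+\lambda\mu\geq\lambda+(1-\lambda)s\geq\lambda$.
  Equality holds only for round spheres, by Lemma \ref{lem:Simon} if $\lambda<1$ and by Theorem \ref{thm:main} if $\lambda=1$.

  Finally, let $1<\lambda\leq\sqrt2$.
  We claim that $s+\lambda\mu>1$.
  For $s<1$ this follows from $\mu\geq1-s$, and for $s=1$ from $\mu>0$.
  For $s>1$, Theorem \ref{thm:profile} gives
  $$s+\lambda\mu-1\geq(s-1)\Big(1-\frac{\lambda}{\sqrt{1+s}}\Big)>0.$$
  Thus the infimum of $s+\lambda\mu$ is $1$, and it is not attained.
\end{proof}

\subsection{The optimal constant}

\begin{proof}[Proof of Theorem \ref{thm:DLM}]
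  Since $|S^\circ|^2=2(H^2-K)$, the Gauss--Bonnet theorem gives
  \begin{equation}\label{eq:GB}
    \int_\Sigma|S^\circ|^2=8\pi(s+g).
  \end{equation}
  Moreover $|S-r^{-1}\Id|^2=|S^\circ|^2+2(H-1/r)^2$ and $r^{-1}\int_\Sigma H=4\pi\mu$, so that
  \begin{equation}\label{eq:expand}
    \int_\Sigma|S-r^{-1}\Id|^2=\int_\Sigma|S^\circ|^2+8\pi\big(s+2(1-\mu)\big).
  \end{equation}
  By Theorem \ref{thm:main} the last term is at most $24\pi s$, with equality only for round spheres.
  In view of \eqref{eq:GB} this proves \eqref{eq:sharpDLM}.
  Along the sequence of Lemma \ref{lem:double} with $g=0$, the quantities \eqref{eq:GB} and \eqref{eq:expand} tend to $8\pi$ and $32\pi$.
  Hence \eqref{eq:DLM} fails for every $C<2$.
\end{proof}

\begin{remark}[Immersed surfaces]\label{rem:immersed}
  Estimates \eqref{eq:main} and \eqref{eq:sharpDLM} also hold for closed connected orientable immersed surfaces, if the normal is chosen so that $\int_\Sigma H\geq0$.
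  Indeed, if $s\geq1$, then $\mu\geq0\geq1-s$.
  If $s<1$, then the immersion is an embedding by the Li--Yau inequality \cite{LiYau}, and the chosen normal is the outer one by Corollary \ref{cor:positive}.
\end{remark}

\begin{remark}[The averaged form]\label{rem:average}
  Let $\bar H=A^{-1}\int_\Sigma H$, and let $C_*$ be the optimal constant in $\|S-\bar H\Id\|_{L^2}\leq C_*\|S^\circ\|_{L^2}$.
  We have
  $$\int_\Sigma|S-\bar H\Id|^2=\int_\Sigma|S^\circ|^2+8\pi(1+s-\mu^2).$$
  For $s\leq1$, Theorem \ref{thm:profile} gives $1+s-\mu^2\leq s\big(\frac32-\frac s2+\sqrt{2-s}\big)$, while for $s\geq1$ we have $1+s-\mu^2\leq2s$.
  Together with \eqref{eq:GB} and Lemma \ref{lem:double}, this shows that
  $$3\leq C_*^2\leq\tfrac52+\sqrt2.$$
  We expect that $C_*^2=3$, which amounts to $\mu^2\geq1-s$ in genus zero, but we do not prove this.
\end{remark}

\subsection{Extremizing sequences}

For a compact set $E\subset\R^3$ let $M(E):=\frac12\int_{\Sp}b_E(\omega)\,d\omega$, where $b_E(\omega)$ is the width of $E$ in the direction $\omega$.
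We use two known facts.
First, Topping \cite{Topping} proved that every surface satisfies
\begin{equation}\label{eq:Topping}
  \int_\Sigma H_+\geq M(\Sigma).
\end{equation}
Second, Minkowski's inequality $M(E)^2\geq4\pi P(E)$ holds for all compact convex sets $E$, with equality only for balls and points \cite[Chapter 7]{Schneider}.

\begin{proof}[Proof of Theorem \ref{thm:extremal}]
  We omit the index $j$, and all limits are taken as $j\to\infty$.

  {\em Step 1.}
  By \eqref{eq:GB} and \eqref{eq:expand}, the assumption means that
  \begin{equation*}
    \frac{s}{s+g}\Big(1+2\,\frac{1-\mu}{s}\Big)\to3.
  \end{equation*}
  The first factor lies in $(0,1]$ and the second is at most $3$.
  Hence $s/(s+g)\to1$ and $(1-\mu)/s\to1$.
  Dividing \eqref{eq:gap} by $s$, we find that $|1-s|/\max\{1,s\}\to0$.
  Therefore $s\to1$, $\mu\to0$, and $g=0$ for large $j$.

  {\em Step 2.}
  Since $A=8\pi$, estimate \eqref{eq:shadow} gives $P\geq4\pi-o(1)$.
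  So Lemma \ref{lem:visible} yields $\int_\Sigma Hm\geq4\pi-o(1)$.
  As $\int_\Sigma H\to0$ and $\int_\Sigma H^2\to8\pi$, we get
  $$8\pi-o(1)\leq\int_\Sigma H(2m-1)\leq\int_\Sigma|H|\leq\Big(A\int_\Sigma H^2\Big)^{1/2}=8\pi+o(1).$$
  It follows that $\int_\Sigma H_+\to4\pi$.

  By \eqref{eq:Topping}, the convex hull $E$ of $\Sigma$ satisfies $M(E)\leq4\pi+o(1)$, while $P(E)\geq P\geq4\pi-o(1)$.
  In particular its diameter is bounded.
  Translate $\Sigma$ so that its circumcenter is the origin.
  The functionals $M$ and $P$ are continuous on convex sets in the Hausdorff metric, so every subsequential limit of $E$ attains equality in Minkowski's inequality with $M=4\pi$, and is thus a unit ball.
  By Blaschke's selection theorem,
  \begin{equation}\label{eq:radius}
    \max_{x\in\Sigma}|x|\to1.
  \end{equation}

  {\em Step 3.}
  The identity $\int_\Sigma H\,x\cdot\nu=A$ gives
  \begin{equation*}
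    \int_\Sigma|x-H\nu|^2=\int_\Sigma|x|^2-16\pi+\int_\Sigma H^2=\int_\Sigma(|x|^2-1)+o(1).
  \end{equation*}
  By \eqref{eq:radius} the right-hand side is at most $o(1)$.
  Hence $\int_\Sigma|x-H\nu|^2\to0$ and $\int_\Sigma\big||x|^2-1\big|\to0$.
  In particular the tangential part of $x$ tends to zero in $L^2$.
  Every subsequential varifold limit is therefore given by a measure $\sigma$ on $\Sp$ of mass $8\pi$, carrying the tangent planes of $\Sp$.

  Let $Y$ be a smooth vector field on $\R^3$ that is tangent to $\Sp$.
  Passing to the limit in $\int_\Sigma\dv_\Sigma Y=2\int_\Sigma Y\cdot H\nu$, we obtain
  $$\int_{\Sp}\dv_{\Sp}Y\,d\sigma=2\int_{\Sp}Y\cdot x\,d\sigma=0.$$
  Every smooth function on $\Sp$ with zero mean is such a divergence, so $\sigma$ is a constant multiple of the area measure.
  The constant is $2$, because the mass is $8\pi$.
  As the limit is unique, the whole sequence converges.
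\end{proof}

\end{document}
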